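\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\bx}{\mathbf x}
\newcommand{\ba}{\mathbf a}
\newcommand{\bc}{\mathbf c}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ind}{Ind}

\title[Equilibria of point charges]{Equilibria of point charges: finiteness in every dimension, and new upper and lower bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that finitely many point charges of one sign have finitely many
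equilibria in every dimension and for every Riesz exponent $\alpha>-1$.
This range is sharp. The three-dimensional Coulomb case is a recent theorem of
Enciso and Peralta-Salas, who also gave a bound of order $N^32^N$ for $N$
charges. We lower their bound for every $N\ge2$, reduce its order to
$N^{5/2}2^N$, and extend it to all isolated equilibria of charges of
arbitrary signs. We also construct Coulomb fields with $(\frac18-o(1))N^2$
nondegenerate equilibria for positive charges and $(\frac1{48}-o(1))N^3$ for
mixed signs, where earlier examples had linearly many. Finiteness comes from a
maximum principle, and the gain of $\sqrt N$ from averaging Petrovskii-type
inequalities over the signs of the charges.
\end{abstract}

\maketitle

\section{Introduction}

Fix $d\ge2$, $N\ge2$ and a real exponent $\alpha>-1$. Consider charges
$q_1,\dots,q_N\in\R\setminus\{0\}$ at distinct sites
$\ba_1,\dots,\ba_N\in\R^d$. On $\Omega:=\R^d\setminus\{\ba_1,\dots,\ba_N\}$ set
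\[
 U(\bx):=\sum_{i=1}^N\frac{q_i}{|\bx-\ba_i|^{\alpha}},\qquad
 E(\bx):=\sum_{i=1}^Nq_i\frac{\bx-\ba_i}{|\bx-\ba_i|^{\alpha+2}},\qquad
 S(\bx):=\sum_{i=1}^N\frac{q_i}{|\bx-\ba_i|^{\alpha+2}},
\]
with $U:=\sum_iq_i\log|\bx-\ba_i|$ if $\alpha=0$. The field $E$ is a constant
multiple of $\nabla U$, and its zeros form the set $\Crit(U)$ of equilibria.
The Newtonian exponent is $\alpha=d-2$, and the \emph{Coulomb case} is $d=3$,
$\alpha=1$.

Whether charges of one sign always have finitely many equilibria was asked by
Morse and Cairns~\cite{MC} and by Eremenko~\cite{Ere}. Shapiro~\cite{Sha}
conjectured that this holds in every dimension. Enciso and
Peralta-Salas~\cite{EPS} recently settled the Coulomb case. They introduced
the set
\[
 Z:=\{\bx\in\Crit(U):S(\bx)\ne0\},
\]
which is all of $\Crit(U)$ for charges of one sign, and proved that in that case
\begin{equation}\label{eq:EPS}
 \#Z\le2^{N-4}(N-1)(9N^2+9N+10).
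\end{equation}
Earlier bounds, which concern nondegenerate or isolated equilibria, are due to
Gabrielov, Novikov and Shapiro~\cite{GNS}, Zolotov~\cite{Zol}, and
Edelsbrunner, Fillmore and Oliveira~\cite{EFO}. For three positive charges
the best nondegenerate bound is six~\cite{GNNS}.

Our first result removes the restrictions on the dimension and the exponent.
It also covers arbitrary signs under the following condition on the sites.
\begin{itemize}
\item[(G)] The sites lying on any one sphere or affine subspace of dimension
$d-2$ are affinely independent.
\end{itemize}

\begin{theorem}\label{thm:finite}
For every $d\ge2$ and $\alpha>-1$ the set $Z$ is finite. In particular,
charges of one sign have finitely many equilibria. If \textup{(G)} holds, then
$\Crit(U)$ is finite whatever the signs of the charges.
\end{theorem}

The range of exponents is sharp: for $\alpha=-1$, every point between two equal
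charges is an equilibrium. Condition (G) is automatic in the plane. In $\R^3$
it says that no three sites are collinear and no four are concyclic, and the
examples in~\cite[Appendix~A]{EPS} show that neither requirement can be dropped.

The second result improves~\eqref{eq:EPS}. Let $\mathcal N$ be the number of
isolated points of $\Crit(U)$, degenerate or not, and with no condition on
$S$. By Theorem~\ref{thm:finite}, $\#Z\le\mathcal N$.

\begin{theorem}\label{thm:upper}
In the Coulomb case, for arbitrary sites and charges,
\begin{equation}\label{eq:upper}
 \mathcal N\le\min\Bigl\{2^{N-4}(N-1)(9N^2-27N+34),\ 544\,N^{5/2}\,2^N\Bigr\}.
\end{equation}
For every $d$ and every odd integer $\alpha\ge1$, one has
$\mathcal N\le C_{d,\alpha}N^{d-1/2}2^N$.
\end{theorem}

The first term in~\eqref{eq:upper} is smaller than~\eqref{eq:EPS} for all
$N\ge2$. For $N=4$, for instance, it is $210$ instead of $570$. The second
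term takes over only when $N$ is about $10^6$, but it is of lower order than
the B\'ezout number of the problem.

Maxwell's conjectured bound $(N-1)^2$ was disproved for $N=5$ by Arathoon, Ball
and Kvalheim~\cite{ABK}. They also found $N$ positive charges with $10N-O(1)$
equilibria, improving on~\cite{EFO}. To our knowledge no superlinear example
was known; see~\cite[Section~1]{BKLNZ}.

\begin{theorem}\label{thm:lower}
In the Coulomb case, as $N\to\infty$, there are configurations of $N$ charges
such that $\Crit(U)=Z$, all equilibria are nondegenerate, and
\begin{enumerate}
\item[(a)] $\#Z\ge(\frac18-o(1))N^2$, with all charges positive;
\item[(b)] $\#Z\ge(\frac1{48}-o(1))N^3$, with charges of both signs.
\end{enumerate}
\end{theorem}

Thus positive charges attain Maxwell's order of growth, and no bound of that
order holds for mixed signs. We do not obtain a polynomial upper bound, which
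remains the main open problem.

We now outline the proofs. A key observation of~\cite{EPS} is that $S$ has no
finite poles on a complex algebraic curve of equilibria. In
Section~\ref{sec:finite} we turn this into a uniform estimate on all branches
of the complexified field. A maximum principle then replaces the compact
Riemann surface used in~\cite{EPS}, which is not available for irrational
exponents. Section~\ref{sec:nondeg} reduces Theorem~\ref{thm:upper} to
counting nondegenerate zeros, and Section~\ref{sec:complex} refines the
intersection count of~\cite{EPS}.

A count of complex zeros cannot tell the given charges from the other choices
of signs $\pm q_i$. In Section~\ref{sec:real} we single out the given signs by
Fourier inversion on $\{\pm1\}^N$. Each Fourier coefficient is expressed by
signatures of quadratic forms, and these are smaller than the B\'ezout number
by a factor comparable to $2^{-k}\binom{k}{\lfloor k/2\rfloor}$, where
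typically $k\approx N/2$. The examples are built in Section~\ref{sec:lower}.

\section{Complex equilibria and a maximum principle}\label{sec:finite}

Put $\beta:=1+\alpha/2>\frac12$. On $\C^d$, the dot denotes the bilinear
product and $|\cdot|$ the Hermitian norm. Let
\[
 L_i(z):=(z-\ba_i)\cdot(z-\ba_i),\qquad
 \Omega_\C:=\{z\in\C^d:L_1(z)\cdots L_N(z)\ne0\}.
\]
As $\beta$ is real, all branches of $q_iL_i^{-\beta}$ have the same modulus.
We treat them together by allowing arbitrary phases:
\[
 \mathcal E:=\Bigl\{(z,w)\in\Omega_\C\times\C^N:\
 |w_i|=|q_i|\,|L_i(z)|^{-\beta}\ \text{for all }i,\quad
 \sum_iw_i(z-\ba_i)=0\Bigr\}.
\]
Write $s:=\sum_iw_i$. On $\mathcal E$, for all $\xi,b\in\C^d$,
\begin{equation}\label{eq:basic}
 s\;\xi\cdot(z-b)=\sum_iw_i\;\xi\cdot(\ba_i-b).
\end{equation}

\begin{lemma}\label{lem:bound}
There is a constant $C$ such that $|s|\le C(1+|z|)^{-1-\beta}$ on
$\mathcal E$. If \textup{(G)} holds, then also $|w_i|\le C(1+|z|)^{-\beta}$
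for every $i$.
\end{lemma}

\begin{proof}
It suffices to show that every sequence in $\mathcal E$ has a subsequence along
which these estimates hold. We may assume that $z$ converges or that
$|z|\to\infty$.

\emph{Case 1: $z$ tends to a real point.} If the limit were a site $\ba_j$,
then
\[
 |w_j|\,|z-\ba_j|\ge|q_j|\,|z-\ba_j|^{1-2\beta}\to\infty,
\]
while the other terms of $\sum_iw_i(z-\ba_i)$ would stay bounded. This is
impossible. So the limit is not a site, and all the $w_i$ are bounded.

\emph{Case 2: $z\to u+\mathrm iv$ with $u,v\in\R^d$ and $v\ne0$.} Let
$J:=\{j:L_j(u+\mathrm iv)=0\}$. The $w_i$ with $i\notin J$ are bounded. For
$j\in J$ we have $v\cdot(\ba_j-u)=0$ and $|\ba_j-u|=|v|$. Take $\xi=v$ and
$b=u$ in~\eqref{eq:basic}, as in~\cite[Proposition~4.2]{EPS}. The terms with
$j\in J$ vanish, and $v\cdot(z-u)\to\mathrm i|v|^2$. Hence $s$ is bounded.

The sites indexed by $J$ lie on a sphere of dimension $d-2$. Under (G) the
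vectors $(1,\ba_j)$, $j\in J$, are therefore linearly independent, and
\begin{equation}\label{eq:J}
 \sum_{j\in J}w_j\,(1,\ba_j)=s\,(1,z)-\sum_{i\notin J}w_i\,(1,\ba_i)
\end{equation}
shows that the remaining $w_j$ are bounded.

\emph{Case 3: $|z|\to\infty$.} We may assume that $z/|z|\to\zeta$ and that each
$|L_i(z)|/|z|$ has a limit in $[0,\infty]$. Let $J$ be the set of indices for
which this limit is $0$. For $i\notin J$ we have $w_i=O(|z|^{-\beta})$. For
$j,j'\in J$, the identity $L_j-L_{j'}=2(\ba_{j'}-\ba_j)\cdot z+O(1)$ gives
$(\ba_j-\ba_{j'})\cdot\zeta=0$. Since the sites are real, also
$(\ba_j-\ba_{j'})\cdot\bar\zeta=0$. In~\eqref{eq:basic} take $\xi=\bar\zeta$,
and let $b$ be a site indexed by $J$, or $b=0$ if $J$ is empty. The terms with
$j\in J$ vanish again, and $\bar\zeta\cdot(z-b)=(1+o(1))|z|$. Hence
$s=O(|z|^{-1-\beta})$.

If $J\ne\varnothing$, then $\zeta\cdot\zeta=0$, so the real and imaginary parts
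of $\zeta$ are linearly independent. The sites indexed by $J$ then lie in an
affine subspace of dimension $d-2$. Under (G), \eqref{eq:J} gives
$w_j=O(|z|^{-\beta})$ for $j\in J$.
\end{proof}

Each $p=(z_0,w)\in\mathcal E$ determines holomorphic germs at $z_0$,
\[
 w_i^p(z):=w_i\Bigl(\frac{L_i(z)}{L_i(z_0)}\Bigr)^{-\beta},\qquad
 E^p(z):=\sum_iw_i^p(z)(z-\ba_i),
\]
where the power equals $1$ at $z_0$. If $z$ is a zero of $E^p$ near $z_0$, then
$(z,w^p(z))$ belongs to $\mathcal E$ and determines the same functions near
$z$. Let $\mathcal X$ be the set of those $p\in\mathcal E$ for which $z_0$ is
not an isolated zero of $E^p$ in $\C^d$.

\begin{lemma}\label{lem:closed}
The set $\mathcal X$ is closed in $\mathcal E$.
\end{lemma}

\begin{proof}
Let $p=(z_0,w)\in\mathcal E\setminus\mathcal X$. Choose a closed ball
$B\subset\Omega_\C$ centered at $z_0$ such that $E^p\ne0$ on $\partial B$. For
$p'\in\mathcal E$ near $p$, the map $E^{p'}$ extends holomorphically to $B$ and
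is uniformly close to $E^p$, so it has no zeros on $\partial B$. Its zeros in
$B$ form a compact analytic subset of the open ball, hence a finite set. Thus
$p'\notin\mathcal X$.
\end{proof}

\begin{proposition}\label{prop:max}
The function $s$ vanishes on $\mathcal X$. If \textup{(G)} holds, then
$\mathcal X$ is empty.
\end{proposition}

\begin{proof}
Let $f:=s$, or let $f:=w_1$ if (G) holds. Since $w_1$ never vanishes, in both
cases it suffices to show that $f=0$ on $\mathcal X$. Fix $\eta>0$ with
$(2N+2)\eta<\beta$ and put
\[
 \psi:=|f|\,\Bigl((1+|z|^2)\prod_i|L_i(z)|\Bigr)^{\eta}.
\]
By Lemma~\ref{lem:bound}, $\psi\to0$ on $\mathcal E$ as $z$ leaves the compact
subsets of $\Omega_\C$. By Lemma~\ref{lem:closed}, the sets
$\mathcal X\cap\{\psi\ge c\}$ with $c>0$ are therefore compact.

Suppose that $f\not\equiv0$ on $\mathcal X$. Then $\psi|_{\mathcal X}$ attains a
positive maximum at some $p=(z_0,w)$. The zero set of $E^p$ has positive
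dimension at $z_0$, so it contains a nonconstant holomorphic disc $\gamma(t)$
with $\gamma(0)=z_0$. The points $p_t:=(\gamma(t),w^p(\gamma(t)))$ lie in
$\mathcal X$. Near $t=0$,
\[
 \log\psi(p_t)=\text{(harmonic function)}+\eta\log\bigl(1+|\gamma(t)|^2\bigr).
\]
This function is subharmonic and has a maximum at $0$, so it is constant. But
its Laplacian is positive wherever $\gamma'\ne0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
An equilibrium $\bx$ gives the point $p=(\bx,(q_i|\bx-\ba_i|^{-2\beta})_i)$ of
$\mathcal E$. At this point $s=S(\bx)$, and $E^p$ is the complexification of
$E$. By Proposition~\ref{prop:max}, $Z$ is discrete, and so is $\Crit(U)$ under
(G). Both sets are definable in the real exponential field, which is
o-minimal~\cite{Wil}, so they have finitely many connected components. Hence
they are finite.
\end{proof}

For charges of one sign o-minimality is not needed. In that case $\Crit(U)$ is
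compact, because it lies in the convex hull of the sites and $|E|\to\infty$ at
each site.

\section{From isolated equilibria to nondegenerate zeros}\label{sec:nondeg}

A degenerate equilibrium may disappear under perturbation. In the Coulomb case,
harmonicity ensures that on average none is lost. The idea is related to
Gichev's theorem that two spherical harmonics of the same degree have a common
zero~\cite{Gic}.

\begin{lemma}\label{lem:nondeg}
In the Coulomb case, let $\mathcal I$ be a finite set of isolated equilibria,
$O$ a neighborhood of $\mathcal I$, and $g>0$ a smooth function on $\Omega$.
There are arbitrarily small $\bc\in\R^3$ such that $gE-\bc$ has at least
$\#\mathcal I$ nondegenerate zeros in $O$.
\end{lemma}

\begin{proof}
Move a point of $\mathcal I$ to the origin. Let $H$ be the first nonzero
homogeneous term of $U-U(0)$, of degree $n\ge2$. Being harmonic, $H$ is not a
function of a single linear form, so $\{\xi:\partial_\xi H=0\}$ has dimension
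at most one. Hence, for almost every unit vector $\ell$ and any basis
$\xi_1,\xi_2$ of $\ell^\perp$, the polynomials $\partial_{\xi_1}H$ and
$\partial_{\xi_2}H$ are linearly independent. We claim that $0$ is then a
nonisolated zero of
\[
 \phi:=\partial_{\xi_1}U+\mathrm i\,\partial_{\xi_2}U=\phi_0+O(|\bx|^n),\qquad
 \phi_0:=\partial_{\xi_1}H+\mathrm i\,\partial_{\xi_2}H .
\]

The vector field $V:=\operatorname{Im}(\bar\phi\,\nabla\phi)$ is divergence
free. It equals $V_0+O(|\bx|^{2n-2})$, where
$V_0:=\operatorname{Im}(\bar\phi_0\nabla\phi_0)$ is homogeneous of degree
$2n-3$. Euler's identity gives $\bx\cdot V_0=0$. By the linear independence
above, $V_0(\bx_0)\ne0$ for some $\bx_0$ with $|\bx_0|=\frac12$; in particular
$\phi_0(\bx_0)\neq0$.

Suppose that $\phi\ne0$ on a punctured ball. This set is simply connected, so
$\phi=|\phi|e^{\mathrm i\theta}$ with $\theta$ single-valued, and
$V=|\phi|^2\nabla\theta$. Put $\theta_\rho:=\theta-\theta(\rho\bx_0)$. The
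divergence theorem for $V\arctan\theta_\rho$ on the punctured ball $B_\rho$
gives
\[
 \int_{B_\rho}\frac{|\phi|^2|\nabla\theta|^2}{1+\theta_\rho^2}
 =\int_{\partial B_\rho}\arctan\theta_\rho\;V\cdot\frac{\bx}{|\bx|}=O(\rho^{2n}).
\]
On a ball centered at $\rho\bx_0$ whose radius is a small fixed multiple of
$\rho$, we have $|\phi|\asymp\rho^{n-1}$ and $|\nabla\theta|\asymp\rho^{-1}$,
and hence $\theta_\rho=O(1)$. So the left-hand side is at least
$c\rho^{2n-1}$ for some $c>0$. Letting $\rho\to0$ gives a contradiction, which
proves the claim.

By the curve selection lemma, $\{\phi=0\}$ contains a nonconstant analytic arc
$\gamma:(-\delta,\delta)\to\R^3$ with $\gamma(0)=0$. Taking a primitive Puiseux
parametrization, we may assume that $\gamma$ is injective. Along the arc,
$gE=\lambda(t)\ell$, where $\lambda(0)=0$ and $\lambda(t)\ne0$ for small
$t\ne0$. For all small $\tau>0$, each half of the arc thus contains a solution
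of one of the two equations $gE=\pm\tau\ell$.

By Sard's and Fubini's theorems, we can choose $\ell$ that works at every point
of $\mathcal I$ and such that $\pm\tau\ell$ are regular values of $gE$ for
almost every $\tau$. For small such $\tau$, the two equations have together at
least $2\,\#\mathcal I$ nondegenerate solutions in $O$. One of them has at
least $\#\mathcal I$.
\end{proof}

\section{A refined count of complex zeros}\label{sec:complex}

Here we prove the first bound in~\eqref{eq:upper}. We use the quadric and the
distance equations of~\cite[Section~5]{EPS}. The difference is that we regard
the field as a section of a quotient bundle. This avoids the zeros at infinity
that arise when its three components are homogenized separately.

Let $Y:=\{[X_0:X:X_4]\in\PP^4:X\cdot X=X_0X_4\}$, and let $\widetilde Y$ be its
blow-up at $[0:0:1]$. Projection from this point gives a birational morphism
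$\pi=[X_0:X]:\widetilde Y\to\PP^3$. Let $\mathcal Q$ be the pullback under
$\pi$ of the tautological quotient bundle $\C^4/\mathcal O(-1)$. On
$M:=\widetilde Y\times\PP^{N-1}$, denote by $u,h,v$ the hyperplane classes of
$\PP^4$, $\PP^3$ and $\PP^{N-1}$. The bundle
\[
 \mathcal V:=\mathcal O(u+2v)^{\oplus(N-1)}\oplus\bigl(\mathcal Q\otimes\mathcal O(3v)\bigr)
\]
is globally generated, and its rank is $N+2=\dim M$. A generic section has
$c_{N+2}(\mathcal V)$ simple zeros. By conservation of number, the
multiplicities of the isolated zeros of any section add up to at most
$c_{N+2}(\mathcal V)$; see~\cite[Chapter~12]{Ful}.

We have $c(\mathcal Q)=1+h+h^2+h^3$. On $\widetilde Y$, the class $u-h$ is the
exceptional divisor, so $u^3=u^2h=uh^2=2$, while $h^3=1$. Therefore
\begin{align}
 c_{N+2}(\mathcal V)&=(u+2v)^{N-1}\bigl(h^3+3vh^2+9v^2h+27v^3\bigr)\notag\\
 &=2^{N-1}\Bigl[1+3(N-1)+\frac92\binom{N-1}2+\frac{27}4\binom{N-1}3\Bigr].\label{eq:chern}
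\end{align}

Put $\Lambda_i:=X_4-2\ba_i\cdot X+|\ba_i|^2X_0$. For $\bc\in\R^3$, let
$\sigma_\bc$ be the section of $\mathcal V$ whose components are
$y_i^2\Lambda_i-y_N^2\Lambda_N$, for $i<N$, and the class of
$\sum_iq_iy_i^3(1,\ba_i)+y_1^3(0,\bc)$. In the chart $[1:z:z\cdot z]$, its
zeros are given by
\begin{equation}\label{eq:system}
 y_1^2L_1(z)=\dots=y_N^2L_N(z),\qquad \sum_iq_iy_i^3(z-\ba_i)=y_1^3\,\bc .
\end{equation}

For $\bc=0$ there is a zero over each site, at $z=\ba_j$ and $y=[e_j]$. It is
isolated and has multiplicity $2^{N-1}$~\cite[Proposition~5.3]{EPS}. Indeed,
set $y_j=1$ and $y':=(y_i)_{i\ne j}$. The last equation
in~\eqref{eq:system} gives $z-\ba_j=O(|y'|^3)$, and the others become
$|\ba_i-\ba_j|^2y_i^2+O(|y'|^5)=0$ for $i\ne j$. For small $\bc$, the section
$\sigma_\bc$ thus has isolated zeros of total multiplicity $N2^{N-1}$ near
these $N$ points.

Let $\mathcal I$ be a finite set of isolated equilibria, and apply
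Lemma~\ref{lem:nondeg} with $g=|\bx-\ba_1|^3$ and a small neighborhood $O$.
Each nondegenerate zero $\bx$ of $gE-\bc$ gives the solution $z=\bx$,
$y_i=|\bx-\ba_i|^{-1}$ of~\eqref{eq:system}. It is simple, because the first
$N-1$ equations determine $y\in\PP^{N-1}$ locally as a function of $z$. It also
lies away from the zeros over the sites. By~\eqref{eq:chern},
\[
 \#\mathcal I\le c_{N+2}(\mathcal V)-N2^{N-1}=2^{N-4}(N-1)(9N^2-27N+34).
\]

\section{Separating the physical sheet from the others}\label{sec:real}

The following inequality is a weighted form of those of Petrovskii and
Oleinik~\cite{PO}, Arnold~\cite{Arn} and Khovanskii~\cite{Kho}. We include the
classical proof.

\begin{lemma}\label{lem:petrovskii}
Give the variables $t_1,\dots,t_n$ positive integer weights
$\omega_1,\dots,\omega_n$. Let $G_1,\dots,G_n$ be real polynomials of weighted
degrees $e_1,\dots,e_n\ge1$ whose leading forms have no common zero in
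$\C^n\setminus\{0\}$. Assume that all complex zeros of $G=(G_j)$ are simple,
and write
\[
 \sum_lh_lT^l:=\prod_{j=1}^n\frac{1-T^{e_j}}{1-T^{\omega_j}} .
\]
Let $P$ be a real polynomial of weighted degree at most $p$ that vanishes at no
complex zero of $G$. Then
\[
 \Ind(P):=\sum_{t\in\R^n,\ G(t)=0}\sgn\bigl(P\det dG\bigr)(t)
 \qquad\text{satisfies}\qquad
 |\Ind(P)|\le\max_j\,(h_j+\dots+h_{j+p}).
\]
\end{lemma}

\begin{proof}
Let $A:=\R[t]/(G)$, and let $A_j$ be the image in $A$ of the polynomials of
weighted degree at most $j$. The leading forms are a regular sequence, so
$\dim A_j=\sum_{l\le j}h_l$. Moreover, $h_l=h_{\sigma-l}$ for
$\sigma:=\sum_j(e_j-\omega_j)$.

The Euler--Jacobi formula states that $\sum f/\det dG=0$ whenever $f$ has
weighted degree less than $\sigma$, the sum being over the complex zeros of
$G$. For unit weights, see~\cite[Chapter~5]{GH}. In general, translate $t$ so
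that no zero has a vanishing coordinate, substitute $t_j=\tau_j^{\omega_j}$,
and apply the unweighted formula to $f\prod_j\tau_j^{\omega_j-1}$.

The real quadratic form $f\mapsto\sum Pf^2/\det dG$ on $A$ is nondegenerate. Its
signature is $\Ind(P)$, since each pair of conjugate zeros contributes one
positive and one negative square. Let $j$ be the largest integer with
$2j+p<\sigma$. The form vanishes on $A_j$, so
\[
 |\Ind(P)|\le\dim A-2\dim A_j=\sum_{j<l<\sigma-j}h_l .
\]
The last sum has at most $p+1$ terms.
\end{proof}

From now on $\alpha\ge1$ is an odd integer. Put
\[
 m:=\frac{\alpha+3}2,\qquad \Pi:=\prod_iL_i,\qquad \Pi_i:=\frac{\Pi}{L_i},\qquad
 \zeta_i:=\Pi_i^m\,|\bx-\ba_i|,\qquad \omega:=2m(N-1)+1 .
\]
Then $\zeta_i^2$ is a polynomial of degree $2\omega$, and
\begin{equation}\label{eq:cleared}
 \Pi^mE=\sum_iq_i\zeta_i\,(\bx-\ba_i).
\end{equation}
Grade $\R[\bx,y_1,\dots,y_N]$ by $\deg x_\nu=1$ and $\deg y_i=\omega$. For $F$
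in this ring and $\eps\in\{\pm1\}^N$, define a function on $\Omega$ by
\[
 F^\eps(\bx):=F\bigl(\bx,\eps_1\zeta_1(\bx),\dots,\eps_N\zeta_N(\bx)\bigr).
\]
We write $F^+$ for the physical sheet $\eps=(1,\dots,1)$. Each
$\Pi\,\partial_\nu\log\zeta_i$ is a polynomial of degree at most $2N-1$. Hence
\[
 D_\nu:=\Pi\,\frac{\partial}{\partial x_\nu}
 +\sum_i(\Pi\,\partial_\nu\log\zeta_i)\,y_i\frac{\partial}{\partial y_i}
\]
is a derivation of the ring that raises degrees by at most $2N-1$. It satisfies
$(D_\nu F)^\eps=\Pi\,\partial_\nu F^\eps$ for every $\eps$.

The next proposition is the main estimate. Recovering a sign condition from
signed counts is familiar from sign determination algorithms~\cite{BKR}. The
central binomial coefficient enters much as it does when parity is approximated
by signs of polynomials~\cite{ABFR}.

\begin{proposition}\label{prop:real}
Let $F=(F_1,\dots,F_d)$ have components of degree at most $e$, where $e\ge1$.
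The number of nondegenerate zeros of $F^+$ in $\Omega$ is at most
\[
 \Bigl\lceil\frac{d(e+2N-1)+3N+3}{\omega}\Bigr\rceil\,e^d\,2^N\sqrt{\frac2{N+1}} .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: Fourier inversion.} Fix $n_0\ge1$ nondegenerate zeros of $F^+$.
They persist if we subtract a small constant vector from $F$. By Sard's theorem
we may thus assume that all zeros of all the maps $F^\eps$ are nondegenerate.
In particular there are countably many. Let
\[
 Q:=\Pi-\delta(1+|\bx|^2)^{N+1}.
\]
Choose $\delta>0$ so that $Q>0$ at the $n_0$ given zeros and $Q\ne0$ at every
zero of every $F^\eps$. The set $\{Q\ge0\}$ is a compact subset of $\Omega$.
Let $n(\eps)$ be the number of zeros of $F^\eps$ in it. Then
\begin{equation}\label{eq:fourier}
 n_0\le n(1,\dots,1)=2^{-N}\sum_{K\subset\{1,\dots,N\}}\widehat n(K),\qquad
 \widehat n(K):=\sum_\eps n(\eps)\prod_{i\in K}\eps_i .
\end{equation}

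\emph{Step 2: a polynomial system adapted to $K$.} Fix $K$ and let $k:=\#K$.
Introduce variables $t_i$, of weight $\omega$ for $i\in K$ and of weight $1$ for
$i\notin K$. Substitute
\[
 y_i=t_i\quad(i\in K),\qquad y_i=\Pi_i^m\,t_i\quad(i\notin K).
\]
This does not raise weighted degrees. Let $G(t,\bx)=0$ be the system
\[
 t_i^2-\Pi_i^{2m}L_i=0\quad(i\in K),\qquad t_i^2-L_i=0\quad(i\notin K),\qquad
 F_\nu=0\quad(1\le\nu\le d).
\]
Its real solutions with $\bx\in\Omega$ correspond bijectively to the pairs
$(\eps,\bx)$ with $F^\eps(\bx)=0$, through $\eps_i=\sgn t_i$. At such a
solution, eliminating $t$ gives
\[
 \det dG=\Bigl(\prod_{i=1}^N2t_i\Bigr)\det dF^\eps(\bx)\ne0 .
\]
Define the polynomial
\[
 P:=\det(D_\mu F_\nu)_{\mu,\nu}\prod_{i\notin K}t_i .
\]
At the same solution the determinant in $P$ equals $\Pi^d\det dF^\eps(\bx)$.
Therefore $\sgn(P\det dG)=\prod_{i\in K}\eps_i$, and
\begin{equation}\label{eq:signed}
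 \widehat n(K)=\sum_{(t,\bx)\in\R^{N+d},\ G=0,\ Q>0}\sgn(P\det dG).
\end{equation}
Both $P$ and $PQ$ have weighted degree at most $p:=d(e+2N-1)+3N+2$.

\emph{Step 3: perturbation.} Replace $F_\nu$ by $F_\nu+\eta x_\nu^e$ in $G$,
leaving $P$ and $Q$ unchanged. The leading forms of the first $N$ equations,
together with $x_1^e,\dots,x_d^e$, vanish only at the origin. So the resultant
of the new leading forms, computed after setting $t_i=\tau_i^\omega$ for
$i\in K$, is a nonzero polynomial in $\eta$. Fix a small real $\eta$ at which it
does not vanish. Next subtract a small generic real vector from $G$, so that
all its complex zeros are simple and avoid the hypersurface $\{PQ=0\}$.

The real zeros with $Q\ge0$ remain in a fixed compact set. Before the
perturbation they were nondegenerate and satisfied $PQ\ne0$. Hence the
right-hand side of~\eqref{eq:signed} does not change, and for the new system
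\[
 \widehat n(K)=\tfrac12\bigl(\Ind(P)+\Ind(PQ)\bigr).
\]

\emph{Step 4: the estimate.} Lemma~\ref{lem:petrovskii} applies with
\[
 \sum_lh_lT^l=(1+T^\omega)^k\,(1+T)^{N-k}\,(1+T+\dots+T^{e-1})^d .
\]
Any $p+1$ consecutive coefficients of the first factor add up to at most
$\lceil(p+1)/\omega\rceil\binom k{\lfloor k/2\rfloor}$. The product of the
other factors has nonnegative coefficients with sum $2^{N-k}e^d$. Since
$\binom k{\lfloor k/2\rfloor}\le2^k/\sqrt{k+1}$, we get
\[
 |\widehat n(K)|\le\Bigl\lceil\frac{p+1}\omega\Bigr\rceil\frac{e^d\,2^N}{\sqrt{k+1}} .
\]
Insert this in~\eqref{eq:fourier}. The proof is completed by the
Cauchy--Schwarz inequality,
\[
 2^{-N}\sum_k\binom Nk\frac1{\sqrt{k+1}}
 \le\Bigl(2^{-N}\sum_k\binom Nk\frac1{k+1}\Bigr)^{1/2}\le\sqrt{\frac2{N+1}} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The first bound in~\eqref{eq:upper} was proved in Section~\ref{sec:complex}.
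Let $\mathcal I$ be a finite set of isolated equilibria, and put
$\Phi:=\sum_iq_iy_i(\bx-\ba_i)$. By~\eqref{eq:cleared}, $\Phi^+=\Pi^mE$.

In the Coulomb case, $m=2$ and $\omega=4N-3$. Apply Lemma~\ref{lem:nondeg} with
$g=\Pi^2$, and then Proposition~\ref{prop:real} with $F=\Phi-\bc$ and $e=4N-2$.
This gives
\[
 \#\mathcal I\le\Bigl\lceil\frac{21N-6}{4N-3}\Bigr\rceil(4N-2)^3\,2^N\sqrt{\frac2{N+1}} .
\]
The product of the first two factors is at most $384N^3$. For $N\ge4$ this holds
because the first factor is at most $6$, and for $N=2,3$ it is checked
directly. As $384\sqrt2<544$, the second bound follows.

In general, each point of $\mathcal I$ is a strict local minimum of
$f:=|\Pi^mE|^2$. For almost every small $\bc\in\R^d$, the function
$f-\bc\cdot\bx$ has a nondegenerate critical point near each of them. These are
nondegenerate zeros of $F^+$, where $F_\nu:=D_\nu(\Phi\cdot\Phi)-c_\nu\Pi$.
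Proposition~\ref{prop:real} applies with $e=2\omega+2N+1$. Since
$N\le\omega\le(\alpha+3)N$, it gives $\#\mathcal I\le C_{d,\alpha}N^{d-1/2}2^N$.
\end{proof}

\section{Coulomb fields with many equilibria}\label{sec:lower}

In this section $d=3$ and $\alpha=1$, and $P_k$ is the $k$th Legendre
polynomial. As in~\cite{ABK}, we obtain harmonic polynomials as rescaled limits
of potentials. Say that a harmonic polynomial $H$ is \emph{realized by $n$
charges} if there are potentials of at most $n$ charges, with sites tending to
infinity, that converge to $H$ locally uniformly after subtracting constants.
The derivatives then converge as well, so nondegenerate critical points
persist.

\begin{lemma}\label{lem:realize}
Let $H=H_1+\dots+H_n$, with $H_k$ harmonic and homogeneous of degree $k$. Then
$H$ is realized by $(n+1)^2$ positive charges. If
$H_k=c_k|\bx|^kP_k(x_1/|\bx|)$ for all $k$, it is realized by $n$ charges on the
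$x_1$-axis.
\end{lemma}

\begin{proof}
Suppose that for $0<\lambda\le1$ we have charges in $\{|\ba|\ge1\}$, bounded
uniformly in $\lambda$, whose potential $V_\lambda$ satisfies
\[
 V_\lambda=V_\lambda(0)+\sum_{k=1}^n\lambda^{n-k}H_k+O(|\bx|^{n+1}).
\]
Then $\lambda^{-n}(V_\lambda(\lambda\bx)-V_\lambda(0))=H(\bx)+O(\lambda)$ on
compact sets, which realizes $H$. To find such charges we use
\[
 \frac1{|\bx-\ba|}=\sum_{k\ge0}\frac{|\bx|^k}{|\ba|^{k+1}}
 P_k\Bigl(\frac{\bx\cdot\ba}{|\bx|\,|\ba|}\Bigr),\qquad|\bx|<|\ba| .
\]

In the axial case, place a charge $q_j$ at $(j,0,0)$ for $1\le j\le n$, and
solve the Vandermonde system $\sum_jq_jj^{-k-1}=\lambda^{n-k}c_k$,
$1\le k\le n$.

In general, let $\sigma$ be the uniform probability measure on the unit sphere.
The measure $\bigl(C+\sum_k(2k+1)\lambda^{n-k}H_k\bigr)\sigma$ is positive if
$C$ is a large constant. It has mass $C$, and its potential in the unit ball is
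$C+\sum_k\lambda^{n-k}H_k$. The spherical harmonics of degree at most $n$ span a
space of dimension $(n+1)^2$ that contains the constants. By Carath\'eodory's
theorem, some positive measure on the sphere with at most $(n+1)^2$ atoms has
the same integrals against them. It therefore has the same mass, and its
potential has the same Taylor polynomial of degree $n$.
\end{proof}

For positive charges, we first create many rays of degenerate equilibria. Each
further charge then adds two equilibria on half of these rays.

\begin{proposition}\label{prop:positive}
For all integers $m,n\ge1$, some configuration of at most $(2m+1)^2+n$ positive
charges has at least $m^2(2n-1)$ nondegenerate equilibria.
\end{proposition}

\begin{proof}
Consider the tesseral harmonic of degree $2m$,
\[
 H:=fg,\qquad f:=\operatorname{Re}(x_1+\mathrm ix_2)^m,\qquad
 g:=|\bx|^mP_{2m}^{(m)}(x_3/|\bx|).
\]
The derivative $P_{2m}^{(m)}$ has $m$ simple zeros in $(-1,1)$. Hence $f$ and
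$g$ vanish together on $2m^2$ open rays off the $x_3$-axis, which come in
opposite pairs. Near each ray, $f$, $g$ and $r:=|\bx|$ are coordinates.

Choose a unit vector $\mathbf e$ that is neither parallel nor orthogonal to any
of the rays. Then $m^2$ of them have a unit direction $\theta$ with
$c:=\theta\cdot\mathbf e\in(0,1)$. For large $R$, let
\[
 W(\bx):=\sum_{j=1}^n\frac{R^j}{|\bx-R^j\mathbf e|}.
\]
On such a ray, $W(r\theta)=\sum_j\varphi(r/R^j)$ with
$\varphi(s):=(1-2cs+s^2)^{-1/2}$. We have $\varphi(s)=1+cs+O(s^2)$ at $0$ and
$\varphi(s)=s^{-1}+O(s^{-2})$ at infinity. So, as $R\to\infty$,
\begin{align*}
 W(R^js\theta)-(n-j)&\longrightarrow\varphi(s)&&(1\le j\le n),\\
 R^{1/2}\bigl(W(R^{j+1/2}s\theta)-(n-j)\bigr)&\longrightarrow s^{-1}+cs&&(1\le j<n),
\end{align*}
with all derivatives, on compact subsets of $s>0$. The limits have nondegenerate
critical points at $s=c$ and $s=c^{-1/2}$, respectively. Fix $R$ so large that
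the restriction of $W$ to each of the $m^2$ rays has at least $2n-1$
nondegenerate critical points.

For $\eta>0$, the critical points of $H+\eta W$ near a ray are the solutions of
\[
 g+\eta\,\partial_fW=0,\qquad f+\eta\,\partial_gW=0,\qquad\partial_rW=0 .
\]
At $\eta=0$, each of the points just found is a nondegenerate solution. By the
implicit function theorem, $H+\eta W$ has at least $m^2(2n-1)$ nondegenerate
critical points for small $\eta>0$. It remains to replace $H$ by $(2m+1)^2$
positive charges, using Lemma~\ref{lem:realize}.
\end{proof}

For mixed signs we alternate between two axes of symmetry at widely separated
scales, in the manner of Viro's patchworking. Let $\nu_k$ be the number of pairs
$(s,t)$ with $P_k'(s)=P_{k+1}'(t)=0$ and $s^2+t^2<1$.

\begin{proposition}\label{prop:signed}
Some configuration of at most $2n$ charges has at least
$\nu_1+\dots+\nu_{n-1}$ nondegenerate equilibria.
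\end{proposition}

\begin{proof}
Let $Y_k:=|\bx|^kP_k(x_1/|\bx|)$ for odd $k$, and $Y_k:=|\bx|^kP_k(x_2/|\bx|)$
for even $k$. On each half-space $\pm x_3>0$, use as coordinates $r=|\bx|$ and
the two ratios $x_1/r$, $x_2/r$. Calling the ratios $s,t$ in the appropriate
order, we have
\[
 Y_k+Y_{k+1}=r^kP_k(s)+r^{k+1}P_{k+1}(t),\qquad r>0,\quad s^2+t^2<1 .
\]
The critical points are given by
\[
 P_k'(s)=P_{k+1}'(t)=0,\qquad r=-\frac{k\,P_k(s)}{(k+1)P_{k+1}(t)}>0 .
\]
At such a point the Hessian is diagonal, with entries $(k+1)r^{k-1}P_{k+1}(t)$,
$r^kP_k''(s)$ and $r^{k+1}P_{k+1}''(t)$. They are nonzero, because the Legendre
polynomials and their derivatives have simple zeros. The involution
$(s,t)\mapsto(-s,-t)$ reverses the sign of $P_k(s)/P_{k+1}(t)$, so exactly half
of the $\nu_k$ pairs give $r>0$. Counting both half-spaces, $Y_k+Y_{k+1}$ has
$\nu_k$ nondegenerate critical points with $x_3\ne0$.

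Now let $H:=\sum_{j=1}^n\tau^{j(j-1)/2}\,Y_j$. For $1\le k<n$, as $\tau\to0$,
\[
 \tau^{k(k+1)/2}H(\tau^{-k}\bx)=\sum_{j=1}^n\tau^{(j-k)(j-k-1)/2}\,Y_j(\bx)
 \longrightarrow Y_k+Y_{k+1}.
\]
For small $\tau>0$, the polynomial $H$ thus has at least $\nu_k$ nondegenerate
critical points with $|\bx|\asymp\tau^{-k}$, for each such $k$. By
Lemma~\ref{lem:realize}, its odd and even parts are each realized by $n$
charges, on the first and second axes respectively.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For (a), apply Proposition~\ref{prop:positive} with
$m=\lfloor\sqrt{N/8}\rfloor$ and $n=N-(2m+1)^2$. This gives
$N^2/8-O(N^{3/2})$ nondegenerate equilibria.

For (b), write the $k-1$ zeros of $P_k'$ as $\sin\vartheta$. They interlace the
zeros of $P_k$, so the angles $\vartheta$ become equidistributed in
$(-\frac\pi2,\frac\pi2)$ as $k\to\infty$~\cite[Section~6.21]{Sze}. The condition
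$\sin^2\vartheta+\sin^2\vartheta'<1$ means $|\vartheta|+|\vartheta'|<\frac\pi2$,
which describes half of the square. Hence $\nu_k=(\frac12+o(1))k^2$.
Proposition~\ref{prop:signed} with $n=\lfloor N/2\rfloor$ gives
$(\frac1{48}-o(1))N^3$ nondegenerate equilibria.

In both cases these equilibria survive small perturbations. We may therefore add
small charges until there are exactly $N$, and move the sites so that they are
not coplanar. The map $(\bx,q)\mapsto(E,S)\in\R^4$ is then a submersion. By
parametric transversality, for almost every $q$ the origin is a regular value
of both $E$ and $(E,S)$ as functions of $\bx$. For such $q$, all equilibria are
nondegenerate, and $(E,S):\Omega\to\R^4$ has no zeros, so $\Crit(U)=Z$.
\end{proof}

\end{document}
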